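\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dimv}{\underline{dim}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\title[Biclosed sets and Coxeter matroids]{Biclosed sets, Bruhat intervals\\ and Coxeter matroids}
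\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Bruhat interval of an arbitrary Coxeter group has a minimum and a maximum in every twisted Bruhat order. For finite groups, this is the theorem of Caselli, D'Adderio and Marietti that Bruhat intervals are Coxeter matroids. To reach all twisted orders we settle two conjectures of Dyer in every finite rank: each biclosed set of roots is an initial section of a reflection ordering, and the biclosed sets form a complete lattice. We also solve a problem on the weak generalized lifting property, and we characterize Bruhat intervals by the edges of their polytopes.
\end{abstract}
\maketitle

\section{Introduction}

A matroid can be defined by the greedy algorithm: however the ground set is ordered, one basis dominates all the others. Gelfand and Serganova \cite{GS} carried this definition over to a Coxeter group $W$, replacing the orderings of the ground set by the translates $\leq^w$ of the Bruhat order. When $W$ is finite, the resulting Coxeter matroids correspond to the polytopes with vertices in a $W$-orbit and edges parallel to roots \cite{BGW}.

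Bruhat intervals are a basic source of examples. Their polytopes were introduced by Kodama and Williams \cite{KW} for symmetric groups, and were studied by Tsukerman and Williams \cite{TW} for Weyl groups. Caselli, D'Adderio and Marietti \cite{CDM} proved that all parabolic Bruhat intervals of all finite Coxeter groups are Coxeter matroids. Barkley \cite{Ba} then showed that, in any Coxeter group, the edges of a Bruhat interval polytope are covering relations (see \cite[Proposition~A.1]{BG}).

In an infinite group, the orders $\leq^w$ are only a small part of a larger family, Dyer's twisted Bruhat orders $\leq_A$ \cite{D92,Ed}. These are indexed by the biclosed sets $A$ of positive roots, and the orders $\leq^w$ correspond to the finite ones. Extrema of lower intervals $[e,v]$ in such orders are governed by Demazure products (see \cite{BJK,DFL} and their references). For a general interval, the polytope detects only the sets $A$ that can be cut out by hyperplanes, and from rank $4$ on there are biclosed sets that cannot (see \cite[\S1]{BDH}).

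The main result of this paper is Theorem~\ref{main}: \emph{every Bruhat interval of every Coxeter group has a minimum and a maximum in every twisted Bruhat order}. No hypothesis on $A$ is left to remove, since $\leq_A$ is a partial order only when $A$ is biclosed.

The argument of \cite{CDM} applies once $A$ is an initial section of a reflection ordering. Dyer conjectured that every biclosed set is such a section, and also that the biclosed sets form a complete lattice, the extended weak order (see \cite[\S2]{D19}). The lattice conjecture was known for finite groups, for affine groups \cite{BS}, and in rank $3$ \cite{BDH}, where the conjecture on reflection orderings is treated as well. We prove both conjectures for all Coxeter groups of finite rank (Theorem~\ref{dyer}).

That proof uses torsion classes of a preprojective algebra, and its ingredients have a history. The reflection functors are those of \cite{BK}. Torsion classes were related to the weak order of finite Weyl groups in \cite{Mi}, to biconvex sets of affine roots in \cite{BKT}, and to the geometry of general root systems in \cite{DST}; their covering relations are studied in \cite{DIRRT}. The idea that the extended weak order should be a quotient of the lattice of torsion classes is, to our knowledge, due to Barkley \cite{Ba}. The use of fusion categories for non-crystallographic groups follows Heng \cite{He}. Our contribution is a count of covering relations along maximal chains (Proposition~\ref{count}), from which both conjectures follow.

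We strengthen \cite{CDM} in two further directions. Its weak generalized lifting property says that the cones spanned by the atom roots and by the coatom roots of an interval meet, and \cite[Problem~3.6]{CDM} asks when each cone contains a generator of the other. We show that this always happens, and that each cone even contains all the labels of a maximal chain (Theorem~\ref{lifting}). We also prove a converse: a finite subset of $W$ whose polytope has only covering relations as edges is a Bruhat interval (Theorem~\ref{converse}). Parabolic quotients are treated in the last section. None of the proofs depends on a classification of Coxeter groups.

\section{Preliminaries and background}

We refer to \cite{BB} for the basic theory. Throughout, $(W,S)$ is a Coxeter system with $S$ finite and Coxeter matrix $(m_{sr})$. Its geometric representation $V$ has basis $\{\alpha_s\}$ and form $(\alpha_s,\alpha_r)=-\cos(\pi/m_{sr})$. We write $\Phi$ and $\Phi^+$ for the roots and the positive roots, $t_\beta$ for the reflection in $\beta$, and
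\[
N(w)=\{\beta\in\Phi^+ : t_\beta w<w\}.
\]
The \emph{label} of a covering relation $x\lhd y$ of the Bruhat order is the root $\beta\in\Phi^+$ with $y=t_\beta x$. Results of \cite{CDM} are numbered as in the arXiv version of April 2019.

A \emph{plane} is a two-dimensional subspace $L\subseteq V$ spanned by roots. By \cite{D90,D91}, the set $\Phi\cap L$ is the root system of a dihedral subgroup $W_L$. We list $\Phi^+\cap L$ in angular order as
\[
a_1,a_2,a_3,\ldots,b_3,b_2,b_1,
\]
and call $a_1$ and $b_1$ the \emph{ends} of $L$. If $W_L$ is finite, then $(a_j)$ and $(b_j)$ are the two ways of reading the same finite list. We have
\begin{equation}\label{dihedral}
\begin{aligned}
t_{a_j}(a_{j-1})&=-a_{j+1} &&\text{if $a_j$ is not an end,}\\
t_{a_i}(b_j)&=a_{2i+j-1} &&\text{if $W_L$ is infinite,}
\end{aligned}
\end{equation}
and the same holds with $a$ and $b$ exchanged.

The Bruhat graph of $W$ induces on each coset $W_Lw$ a copy of the Bruhat graph of $W_L$ \cite[Theorem~1.4]{D91}. This gives the first two parts of the next statement; the third follows from \cite[Lemma~3.1]{D91}.

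\begin{pro}\label{planes}
Let $L$ be a plane and $w\in W$.
\begin{enumerate}
\item If $\beta\in\Phi^+\cap L$ is not an end, then $t_{a_1}$ and $t_{b_1}$ are shorter than $t_\beta$.
\item The ends can be named so that $N(w)\cap L=\{a_1,\ldots,a_j\}$ with $j\geq0$. If $w\lhd w'$ has its label in $L$, then the label is $a_{j+1}$ or $b_1$, and $N(w')\cap L$ is $\{a_1,\ldots,a_{j+1}\}$ or $\{b_1,\ldots,b_{j+1}\}$, respectively. If $w'\lhd w$ has its label in $L$, then the label is $a_j$ or $a_1$, and $N(w')\cap L$ is $\{a_1,\ldots,a_{j-1}\}$ or $\{b_1,\ldots,b_{j-1}\}$, respectively.
\item A Bruhat interval of length $2$ has two maximal chains, and the labels of either chain span the same plane.
\end{enumerate}
\end{pro}

A \emph{reflection ordering} is a total ordering $\preceq$ of $\Phi^+$ that restricts to the angular order, or to its reverse, on every plane. An \emph{initial section} is a lower set of such an ordering. A saturated chain of $W$ is \emph{increasing} if its labels increase from the bottom up.

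\begin{pro}[{\cite[Proposition~4.3]{D93}}]\label{unique}
For each reflection ordering, each Bruhat interval has exactly one increasing maximal chain.
\end{pro}

A set $A\subseteq\Phi^+$ is \emph{closed} if it contains every root that is a nonnegative combination of two of its elements. The smallest closed set containing $A$ is denoted $\overline A$; it lies in $\Cone(A)$. The set $A$ is \emph{biclosed} if $A$ and $\Phi^+\setminus A$ are closed. Initial sections are biclosed, and so are the sets $N(w)$. We put
\[
H(A)=A\cup-(\Phi^+\setminus A).
\]
The rule $H(w\cdot A)=wH(A)$ defines an action of $W$ on the subsets of $\Phi^+$, and this action preserves biclosed sets \cite[\S4]{D19}.

For $A\subseteq\Phi^+$, let $\leq_A$ be the reflexive and transitive relation generated by
\[
x<_A t_\beta x\qquad\text{for $\beta\in\Phi^+$ outside the symmetric difference $N(x)\,\triangle\,A$}.
\]
Thus $\leq_A$ is obtained by reversing the edges of the Bruhat graph whose roots lie in $A$. It is a partial order if and only if $A$ is biclosed \cite{Ed}, and it is then called a \emph{twisted Bruhat order}. Complementing $A$ reverses the order. For $A=N(w)$ we recover the order $\leq^w$, where $x\leq^wy$ means $w^{-1}x\leq w^{-1}y$.

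\section{Biclosed sets are initial sections}

In this section we construct a complete lattice $\cL$ that maps onto the biclosed sets, and whose maximal chains give reflection orderings.

We need a fusion category $\cC$ with self-dual objects $X_{sr}=X_{rs}$, for $s\neq r$ in $S$, such that
\[
\FP X_{sr}=2\cos(\pi/m_{sr}).
\]
For each finite $m\geq3$, the Verlinde category of $\mathfrak{sl}_2$ at level $m-2$ has a self-dual object of dimension $2\cos(\pi/m)$ \cite[\S8.18]{EGNO}. We take the Deligne product of finitely many of these categories, and set $X_{sr}=0$ if $m_{sr}=2$ and $X_{sr}=\mathbf 1\oplus\mathbf 1$ if $m_{sr}=\infty$. If every $m_{sr}$ is $2$, $3$ or $\infty$, one may simply take finite-dimensional vector spaces.

We use only the following facts \cite[Chapter~4]{EGNO}. The category $\cC$ is abelian of finite length and $\otimes$ is exact. The Frobenius--Perron dimension $\FP$ is additive, multiplicative, and positive on nonzero objects. The unit $\mathbf 1$ is a summand of $Y\otimes Y^*$ whenever $Y\neq0$. We suppress associativity constraints, and fix duality morphisms $\ev$ and $\coev$ for each $X=X_{sr}$. They give a bijection
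\[
\Hom(X\otimes Y,Z)\to\Hom(Y,X\otimes Z),\qquad f\mapsto f^\flat=(1\otimes f)(\coev\otimes1),
\]
with inverse $g\mapsto(\ev\otimes1)(1\otimes g)$.

\begin{defi}
Consider objects $M_s$ of $\cC$, for $s\in S$, and morphisms $f_{sr}\colon X_{sr}\otimes M_r\to M_s$, for $s\neq r$. Put $\widetilde M_s=\bigoplus_{r\neq s}X_{sr}\otimes M_r$, and let
\[
\inn_s\colon\widetilde M_s\to M_s,\qquad \out_s\colon M_s\to\widetilde M_s
\]
have components $f_{sr}$ and $f_{rs}^\flat$, respectively. These data form a \emph{module} $M$ if $\inn_s\out_s=0$ for every $s$. The \emph{dimension vector} of $M$ is $\dimv M=\sum_s\FP(M_s)\,\alpha_s\in V$.
\end{defi}

With the evident morphisms, modules form an abelian category $\cP$ of finite length, in which kernels and cokernels are computed at each vertex $s$. For $Y\in\cC$, tensoring every $M_s$ on the right by $Y$ is an exact functor $M\mapsto M\otimes Y$.

Fix $s\in S$. Let $\cS_s$ be the category of modules with $M_r=0$ for all $r\neq s$. Let $\cP^s$ consist of the modules with $\inn_s$ epic, and $\cP_s$ of those with $\out_s$ monic. Equivalently, these are the modules with no nonzero morphism to $\cS_s$, respectively from $\cS_s$. Replacing $M_s$ by the image of $\inn_s$ gives a submodule $\rad_sM\in\cP^s$ with quotient in $\cS_s$. The kernel of $\out_s$ gives a submodule $\soc_sM\in\cS_s$ with quotient in $\cP_s$.

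\begin{lem}\label{functors}
There are functors $\Sigma^+\colon\cP\to\cP_s$ and $\Sigma^-\colon\cP\to\cP^s$, commuting with each $-\otimes Y$, with the following properties.
\begin{enumerate}
\item There are morphisms $\Sigma^-M\to M\to\Sigma^+M$ that are the identity at every vertex $r\neq s$. Moreover $\Sigma^+M=\Sigma^+\rad_sM$.
\item The functors restrict to mutually inverse equivalences between $\cP^s$ and $\cP_s$, which preserve short exact sequences.
\item If $M\in\cP^s$, then $\dimv\Sigma^+M=s(\dimv M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi=\out_s\inn_s$, an endomorphism of $\widetilde M_s$. For $r\neq s$, the contribution of $s$ to $\inn_r\out_r$ is
\[
f_{rs}f_{sr}^\flat=(\ev\otimes1)\,(1\otimes f_{rs}^\flat f_{sr})\,(\coev\otimes1).
\]
It depends only on $f_{rs}^\flat f_{sr}$, which is a block of $\varphi$. Hence we obtain a new module if we replace $M_s$, $\inn_s$, $\out_s$ by any other factorization of $\varphi$ whose composite in the opposite order is zero.

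For $\Sigma^+M$, factor $\varphi$ as $\widetilde M_s\to\ker\inn_s\hookrightarrow\widetilde M_s$. For $\Sigma^-M$, factor it as $\widetilde M_s\twoheadrightarrow\operatorname{coker}\out_s\to\widetilde M_s$. The morphisms in (1) are induced at the vertex $s$ by $\inn_s$ and by $\out_s$. Passing to $\rad_sM$ changes neither $\varphi$ nor $\ker\inn_s$, so (1) holds.

An epimorphism is the cokernel of its kernel, and dually. This gives the equivalences in (2), and exactness follows from the snake lemma. Finally, if $\inn_s$ is epic, then
\[
\FP(\ker\inn_s)=\sum_{r\neq s}2\cos(\pi/m_{sr})\FP M_r-\FP M_s,
\]
which is (3).
\end{proof}

A \emph{torsion class} is a nonempty class $\cT$ of modules closed under quotients and extensions. We write $\cT^\perp$ for the class of modules that receive no nonzero morphism from $\cT$. Every module has a unique submodule in $\cT$ with quotient in $\cT^\perp$.

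Let $\cL$ be the set of torsion classes that are stable under all functors $-\otimes Y$, ordered by inclusion. It is a complete lattice. Meets are intersections, and the join of a family consists of the modules filtered by modules from the family. We use $\lhd$ for its covering relations too.

The classes $\cS_s$ and $\cP^s$ belong to $\cL$. If $\cT\in\cL$ is not contained in $\cP^s$, then it contains a nonzero module of $\cS_s$. It then contains all of $\cS_s$, because $Z$ is a summand of $Y\otimes Y^*\otimes Z$ for $Y\neq0$. So $\cL$ is the disjoint union of two intervals, its \emph{$s$-halves}
\[
\cL_s^-=[0,\cP^s],\qquad \cL_s^+=[\cS_s,\cP].
\]

\begin{lem}\label{sigma}
There is an involution $\sigma_s$ of the set $\cL$ that restricts to order isomorphisms between the two $s$-halves. For $\cT\in\cL_s^-$, it satisfies
\[
\sigma_s\cT=\{M: M/\soc_sM\in\Sigma^+\cT\},\qquad (\sigma_s\cT)^\perp=\Sigma^+(\cT^\perp\cap\cP^s).
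\]
\end{lem}

\begin{proof}
By a torsion pair in $\cP$, $\cP^s$ or $\cP_s$ we mean two isomorphism-closed subclasses, with no nonzero morphisms from the first to the second, such that every object has a submodule in the first with quotient in the second.

The map $\cT\mapsto(\cT,\cT^\perp\cap\cP^s)$ is a bijection from the torsion classes contained in $\cP^s$ to the torsion pairs in $\cP^s$. Indeed, a pair $(\cT,\mathcal G)$ in $\cP^s$ extends to the pair $(\cT,\{M:\rad_sM\in\mathcal G\})$ in $\cP$, as one sees by decomposing $\rad_sM$. Dually, $\cT\mapsto(\cT\cap\cP_s,\cT^\perp)$ is a bijection from the torsion classes containing $\cS_s$ to the torsion pairs in $\cP_s$. Here $\cT$ is recovered as $\{M:M/\soc_sM\in\cT\cap\cP_s\}$.

By Lemma~\ref{functors}(2), the functor $\Sigma^+$ identifies the torsion pairs in $\cP^s$ with those in $\cP_s$. All these bijections preserve inclusion of the first classes and their stability under $-\otimes Y$. We let $\sigma_s$ be the composite bijection on $\cL_s^-$ and its inverse on $\cL_s^+$.
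\end{proof}

The \emph{heart} of a cover $\cU\lhd\cU'$ in $\cL$ is $\cU'\cap\cU^\perp$. The cover has \emph{type} $\beta\in\Phi^+$ if its heart contains a module whose dimension vector is a positive multiple of $\beta$. It \emph{crosses} $s$ if $\cU\in\cL_s^-$ and $\cU'\in\cL_s^+$. For example, $0\lhd\cS_s$ and $\cP^s\lhd\cP$ are covers that cross $s$.

\begin{lem}\label{cover}
Let $\cU\lhd\cU'$ be a cover in $\cL$.
\begin{enumerate}
\item If it crosses $s$, then $\cU'=\sigma_s\cU$, and it has type $\alpha_s$ and no other type.
\item If it does not cross $s$, then it does not have type $\alpha_s$. For $\beta\neq\alpha_s$, it has type $\beta$ if and only if $\sigma_s\cU\lhd\sigma_s\cU'$ has type $s\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since we have a cover, $\cU=\cU'\cap\cP^s$. For $M\in\cU$, the morphism $M\to\Sigma^+M$ has its cokernel in $\cS_s\subseteq\cU'$, so $\Sigma^+M\in\cU'$. It follows that $\sigma_s\cU\subseteq\cU'$.

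Now let $M\in\cU$ and $Q=M/\soc_sM$, so that $Q\in\cU\cap\cP_s$. The morphism $\Sigma^-Q\to Q$ has its kernel and cokernel in $\cS_s$, and the cokernel vanishes because $Q\in\cP^s$. Hence $\Sigma^-Q\in\cU'\cap\cP^s=\cU$. Therefore $Q\in\Sigma^+\cU$, that is, $M\in\sigma_s\cU$. We have shown that $\cU\subsetneq\sigma_s\cU\subseteq\cU'$, and so $\sigma_s\cU=\cU'$.

The heart contains $\cS_s$. Conversely, let $M$ lie in the heart. Then $\rad_sM\in\cU^\perp\cap\cP^s$, so $\Sigma^+M\in(\sigma_s\cU)^\perp=(\cU')^\perp$. The morphism $M\to\Sigma^+M$ is therefore zero. As it is the identity away from $s$, we get $M\in\cS_s$.

(2) A nonzero module of $\cS_s$ in the heart would force the cover to cross $s$. For the second claim, we may assume by symmetry that $\cU,\cU'\in\cL_s^-$. By Lemma~\ref{sigma}, the heart of $\sigma_s\cU\lhd\sigma_s\cU'$ is the image under $\Sigma^+$ of the heart of $\cU\lhd\cU'$. Now apply Lemma~\ref{functors}(3).
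\end{proof}

Maximal chains of $\cL$ may be infinite and may have dense parts. Nevertheless, each of them meets every root exactly once.

\begin{pro}\label{count}
For every $\beta\in\Phi^+$ there is a unique function $\epsilon_\beta\colon\cL\to\{0,1\}$, with $\epsilon_\beta(0)=0$ and $\epsilon_\beta(\cP)=1$, such that every maximal chain of every interval $[\cT,\cT']$ contains exactly $\epsilon_\beta(\cT')-\epsilon_\beta(\cT)$ covers of type $\beta$. Moreover, $\epsilon_{s\beta}=\epsilon_\beta\circ\sigma_s$ whenever $\beta\neq\alpha_s$.
\end{pro}

\begin{proof}
Maximal chains exist by Zorn's lemma, so uniqueness is clear.

Consider a maximal chain of $[\cT,\cT']$, where $\cT\in\cL_s^-$ and $\cT'\in\cL_s^+$. Let $\cU$ be the join of its members in $\cL_s^-$, and $\cU'$ the meet of its members in $\cL_s^+$. Then $\cU\in\cL_s^-$ and $\cU'\in\cL_s^+$, because the halves are intervals. By maximality, both belong to the chain and $\cU\lhd\cU'$. So the chain has exactly one cover crossing $s$. By Lemma~\ref{cover}, the indicator function of $\cL_s^+$ serves as $\epsilon_{\alpha_s}$.

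Every positive root is reached from a simple root by simple reflections, through positive roots. It thus suffices to assume that $\epsilon_\beta$ exists, with $\beta\neq\alpha_s$, and to show that $\epsilon=\epsilon_\beta\circ\sigma_s$ has the properties required of $\epsilon_{s\beta}$.

For an interval contained in one $s$-half, the count is correct by Lemma~\ref{cover}(2). Otherwise, split the chain at its cover $\cU\lhd\cU'$ crossing $s$. This cover has neither type $\beta$ nor type $s\beta$. So the number of covers of type $s\beta$ in the chain is
\[
\bigl(\epsilon(\cU)-\epsilon(\cT)\bigr)+\bigl(\epsilon(\cT')-\epsilon(\cU')\bigr).
\]
Since $\sigma_s$ exchanges $\cU$ and $\cU'$, we have
\[
\epsilon(\cU)=\epsilon_\beta(\cU')=\epsilon_\beta(\cU)=\epsilon(\cU'),
\]
and the number is $\epsilon(\cT')-\epsilon(\cT)$. Applied to the covers $0\lhd\cS_s$ and $\cP^s\lhd\cP$, the same equalities give $\epsilon(0)=0$ and $\epsilon(\cP)=1$.
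\end{proof}

For $\cT\in\cL$, we define $A(\cT)=\{\beta\in\Phi^+:\epsilon_\beta(\cT)=1\}$. By Proposition~\ref{count}, this set increases with $\cT$, it contains $\alpha_s$ exactly when $\cT\in\cL_s^+$, and
\begin{equation}\label{equivariant}
A(\sigma_s\cT)=s\cdot A(\cT).
\end{equation}

\begin{pro}\label{chains}
For every maximal chain of $\cL$ there is a reflection ordering that has $A(\cT)$ as an initial section for all $\cT$ in the chain. In particular, every $A(\cT)$ is biclosed.
\end{pro}

\begin{proof}
We claim that a cover $\cU\lhd\cU'$ of type $\gamma$ has no other type, and satisfies $A(\cU')=t_\gamma\cdot A(\cU)$. For simple $\gamma$, this follows from Lemma~\ref{cover} and \eqref{equivariant}. By the same two results, the claim passes from a root $\gamma\neq\alpha_s$ to $s\gamma$. So it holds for all $\gamma$.

Given a maximal chain, order $\Phi^+$ according to the positions of the covers of each type. This is a total ordering $\preceq$, and $A(\cT)$ is a lower set of it for every $\cT$ in the chain. Fix $\gamma$, let $\cU\lhd\cU'$ be its cover, and put
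\[
K=\{\beta:\beta\prec\gamma\}\cup\{-\beta:\beta\succ\gamma\}.
\]
Then $H(A(\cU))=K\cup\{-\gamma\}$ and $H(A(\cU'))=K\cup\{\gamma\}$. By the claim, $t_\gamma K=K$.

We apply this in a plane $L$, using \eqref{dihedral}. Taking for $\gamma$ a root $a_j$ that is not an end, we see that $a_{j-1}\prec a_j$ if and only if $a_j\prec a_{j+1}$. Thus the sequence $(a_j)$ is monotone, and so is $(b_j)$. This settles the case where $W_L$ is finite.

If $W_L$ is infinite, taking $\gamma=a_i$ shows that $b_j\prec a_i$ if and only if $a_{2i+j-1}\prec a_i$, that is, if and only if $(a_j)$ is decreasing. In the same way, $a_j\prec b_i$ if and only if $(b_j)$ is decreasing. So the ordering of $L$ is $a_1\prec a_2\prec\cdots\prec b_2\prec b_1$ or its reverse.
\end{proof}

\begin{pro}\label{join}
If $\cT=\bigvee_{i\in I}\cT_i$ in $\cL$, then $A(\cT)=\overline{\bigcup_{i\in I}A(\cT_i)}$.
\end{pro}

\begin{proof}
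We may assume $I\neq\emptyset$. The set $A(\cT)$ is closed and contains each $A(\cT_i)$. For the other inclusion, let $\beta\in A(\cT)$ lie in no $A(\cT_i)$. We show that $\beta$ lies strictly between the ends of some plane, and that both ends belong to $A(\cT)$. By Proposition~\ref{planes}(1), the result then follows by induction on $\ell(t_\beta)$.

For each $i$, choose a maximal chain of $\cL$ through $\cT_i$ and $\cT$. Let $\preceq_i$ be its reflection ordering, and let $\cU_i$ be the lower term of its cover of type $\beta$. Then $\cT_i\subseteq\cU_i\subseteq\cT$, so that $\bigvee_i\cU_i=\cT$. Also $A(\cU_i)=\{\gamma:\gamma\prec_i\beta\}$.

Take a reduced expression $t_\beta=s_1\cdots s_n$. The roots $\rho_j=s_1\cdots s_{j-1}\alpha_{s_j}$ form the set $N(t_\beta)$, so $\beta=\rho_k$ for some $k$. Put $\tau_j=\sigma_{s_{j-1}}\cdots\sigma_{s_1}$, with $\tau_1$ the identity. By \eqref{equivariant}, for all $\cU\in\cL$,
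\[
\tau_j\,\cU\in\cL_{s_j}^+\iff\rho_j\in A(\cU).
\]
Suppose that, for each $j<k$, the root $\rho_j$ belongs either to all the sets $A(\cU_i)$ or to none. Then, for each $j<k$, the classes $\tau_j\,\cU_i$ all lie in the same $s_j$-half. The involution $\sigma_{s_j}$ preserves joins within a half, so induction on $j$ gives $\tau_k\cT=\bigvee_i\tau_k\,\cU_i$. All the classes $\tau_k\,\cU_i$ lie in $\cL_{s_k}^-$, and hence so does $\tau_k\cT$. This contradicts $\beta\in A(\cT)$.

Therefore $\rho\prec_i\beta\prec_{i'}\rho$ for some $\rho\in N(t_\beta)$ and some $i,i'\in I$. Let $L$ be the plane spanned by $\rho$ and $\beta$. The sum of the positive roots $\rho$ and $-t_\beta\rho$ is a positive multiple of $\beta$, so $\beta$ is not an end of $L$. The orderings $\preceq_i$ and $\preceq_{i'}$ are opposite on $L$, so each end precedes $\beta$ in one of them. Thus both ends lie in $A(\cU_i)\cup A(\cU_{i'})\subseteq A(\cT)$.
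\end{proof}

We can now prove Dyer's conjectures.

\begin{thm}\label{dyer}
Let $(W,S)$ be a Coxeter system of finite rank.
\begin{enumerate}
\item Every biclosed set is an initial section of a reflection ordering. More generally, the members of any chain of biclosed sets are initial sections of a single reflection ordering.
\item The closure of any union of biclosed sets is biclosed. In particular, the biclosed sets form a complete lattice under inclusion.
\end{enumerate}
\end{thm}

\begin{proof}
For a biclosed set $B$, let $\cT_B$ be the join of all $\cT\in\cL$ with $A(\cT)\subseteq B$. By Proposition~\ref{join}, $A(\cT_B)\subseteq B$. Since $A(\cS_s)=\{\alpha_s\}$, we have
\begin{equation}\label{simple}
\alpha_s\in B\iff\alpha_s\in A(\cT_B).
\end{equation}
It follows that $A(\sigma_s\cT_B)=s\cdot A(\cT_B)\subseteq s\cdot B$, and so $\sigma_s\cT_B\subseteq\cT_{s\cdot B}$. Replacing $B$ by $s\cdot B$ gives $\sigma_s\cT_{s\cdot B}\subseteq\cT_B$. By \eqref{simple}, the two terms of each inclusion lie in the same $s$-half. Hence $\sigma_s\cT_B=\cT_{s\cdot B}$.

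Consequently $A(\cT_{w\cdot B})=w\cdot A(\cT_B)$ for all $w\in W$. Applying \eqref{simple} to $w\cdot B$, we find that $w^{-1}\alpha_s$ belongs to $H(B)$ if and only if it belongs to $H(A(\cT_B))$. Every root has this form, and so $A(\cT_B)=B$.

The map $B\mapsto\cT_B$ preserves inclusions. A chain of biclosed sets therefore lifts to a chain of $\cL$, which extends to a maximal one, and (1) follows from Proposition~\ref{chains}. For (2), Proposition~\ref{join} gives $\overline{\bigcup_iB_i}=A(\bigvee_i\cT_{B_i})$, which is biclosed.
\end{proof}

\section{A lifting property for chains}

For $u<v$, let $R'(u,v)$ be the set of labels of the covers $u\lhd x\leq v$, and $R(u,v)$ the set of labels of the covers $u\leq x\lhd v$. These sets meet for all $u<v$ only when $W$ is finite and simply laced \cite{CS}, whereas their cones always have a common nonzero vector \cite[Theorem~3.5]{CDM}. The next result solves \cite[Problem~3.6]{CDM}. That problem is phrased with right multiplication, which amounts to inverting $u$ and $v$.

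\begin{thm}\label{lifting}
Let $u<v$. The interval $[u,v]$ has a maximal chain with all labels in $\overline{R'(u,v)}$, and a maximal chain with all labels in $\overline{R(u,v)}$. In particular,
\[
R(u,v)\cap\Cone R'(u,v)\neq\emptyset\quad\text{and}\quad R'(u,v)\cap\Cone R(u,v)\neq\emptyset.
\]
\end{thm}

\begin{proof}
Fix a reflection ordering. Call an increasing chain $x_0\lhd\cdots\lhd x_k$, with labels $\beta_1,\ldots,\beta_k$, \emph{low} if every root of $N(x_0)$ precedes $\beta_1$.

We first check that $x_1\lhd\cdots\lhd x_k$ is then low as well. It suffices to show that $\gamma\prec\beta_1$ for every $\gamma\in N(x_1)$ outside $N(x_0)\cup\{\beta_1\}$. Apply Proposition~\ref{planes}(2) to $x_0$ and the plane spanned by $\gamma$ and $\beta_1$. The existence of $\gamma$ forces $\beta_1=b_1$ and $a_1\in N(x_0)$. So $a_1\prec\beta_1$, and $\beta_1$ is the last root of the plane.

We now prove by induction on $k$ that the labels of a low chain lie in $\overline{R'(x_0,x_k)}$. This is clear for $k=1$, and for $k\geq2$ only $\beta_k$ needs attention. Write $[x_{k-2},x_k]=\{x_{k-2},x_{k-1},y,x_k\}$, and let $\gamma$ be the label of $x_{k-2}\lhd y$. The roots $\beta_{k-1}$, $\beta_k$, $\gamma$ lie in a plane $L$. With the notation of Proposition~\ref{planes}(2) for $x_{k-2}$, we have $\{\beta_{k-1},\gamma\}=\{a_{j+1},b_1\}$.

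One of these two roots is the last root of $L$. This is obvious if $j=0$; if $j\geq1$, then $a_1\prec\beta_{k-1}$, so $b_1$ is last. As $\beta_{k-1}\prec\beta_k$, the last root is $\gamma$, and
\[
\beta_{k-1}\prec\beta_k\preceq\gamma.
\]
Thus $x_0\lhd\cdots\lhd x_{k-2}\lhd y$ is a low chain of length $k-1$. By induction, both $\gamma$ and $\beta_{k-1}$ lie in $\overline{R'(x_0,x_k)}$, and hence so does $\beta_k$.

If $N(u)$ is an initial section of the ordering, then the increasing maximal chain of $[u,v]$ is low. This proves the first assertion.

For the second, call an increasing chain \emph{high} if $\beta_k$ precedes every root outside $N(x_k)$. Removing the top of a high chain leaves a high chain. Indeed, if $\gamma\neq\beta_k$ lies in $N(x_k)\setminus N(x_{k-1})$, then in the plane of $\gamma$ and $\beta_k$ we must have $\beta_k=a_1$ and $b_1\notin N(x_k)$, so that $\beta_k\prec\gamma$.

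Write $[x_0,x_2]=\{x_0,x_1,y,x_2\}$, and let $\gamma$ be the label of $y\lhd x_2$. In the plane of this interval, Proposition~\ref{planes}(2) for $x_2$ gives $\{\beta_2,\gamma\}=\{a_1,a_j\}$. Either these are the two ends, or $b_1\notin N(x_2)$ and $a_1$ comes first. In both cases one of them is the first root of the plane, whence $\gamma\preceq\beta_1\prec\beta_2$. So $y\lhd x_2\lhd\cdots\lhd x_k$ is high, and by induction all labels of a high chain lie in $\overline{R(x_0,x_k)}$. It remains to choose an ordering having $N(v)$ as an initial section.

The last label of the first chain and the first label of the second chain lie in the two displayed intersections.
\end{proof}

\section{Bruhat intervals are Coxeter matroids for all twisted orders}

Once Theorem~\ref{dyer} is available, the main theorem follows by concatenating increasing chains, as in the proof of \cite[Theorem~4.4]{CDM}.

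\begin{thm}\label{main}
Let $(W,S)$ be a Coxeter system, let $u\leq v$, and let $A$ be a biclosed set. Then $[u,v]$ has a minimum $\mu_A$ and a maximum with respect to $\leq_A$. Moreover:
\begin{enumerate}
\item $\mu_A$ is the only $x\in[u,v]$ such that all covers $u\leq y\lhd x$ have labels in $A$ and all covers $x\lhd y\leq v$ have labels outside $A$;
\item if $A$ is an initial section of $\preceq$, then $\mu_A$ is the element of the increasing maximal chain of $[u,v]$ at which the labels leave $A$;
\item if $A\subseteq A'$ are biclosed, then $\mu_A\leq\mu_{A'}$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{dyer}, there is a reflection ordering with initial section $A$; fix any such ordering. Let $x$ satisfy the condition in (1). The increasing maximal chain of $[u,x]$ ends with a label in $A$, so all its labels are in $A$. Likewise, no label of the increasing maximal chain of $[x,v]$ is in $A$. The concatenation of the two chains is increasing, so by Proposition~\ref{unique} the element $x$ is the one described in (2).

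Every $\leq_A$-minimal element of $[u,v]$ satisfies the condition in (1). The finite poset $([u,v],\leq_A)$ thus has a single minimal element, which is its minimum. The maximum is $\mu_{\Phi^+\setminus A}$. For (3), apply (2) to an ordering having both $A$ and $A'$ as initial sections.
\end{proof}

\begin{rem}
Theorem~\ref{main} also holds when $S$ is infinite. An interval lies in a parabolic subgroup of finite rank, and a biclosed set restricts to a biclosed set of that subgroup.
\end{rem}

\section{Structure of Bruhat interval polytopes}

The form on $V$ may be degenerate, so we work in $V\oplus V^*$ with the form $(v+\xi,v'+\xi')=(v,v')+\xi(v')+\xi'(v)$. The group $W$ acts on this space by reflections. Fix a point $p$ with $(p,\alpha_s)<0$ for all $s\in S$. If $x<t_\beta x$, then
\begin{equation}\label{step}
t_\beta x(p)=x(p)+c\beta\qquad\text{with }c>0.
\end{equation}
For a finite nonempty set $\cM\subseteq W$, let $\Delta_\cM$ be the convex hull of the points $x(p)$ with $x\in\cM$. By \eqref{step}, $(p,w(p))<(p,p)$ for all $w\neq e$. Hence these points are distinct and all of them are vertices.

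The next statement is \cite[Theorem~5.1]{CDM} for finite groups; for infinite groups, see \cite{Ba}. We include the proof because we need the description of the face.

\begin{pro}\label{faces}
Let $f$ be a linear form, and put $A=\{\beta\in\Phi^+:f(\beta)<0\}$ and $A'=\{\beta\in\Phi^+:f(\beta)\leq0\}$. The face of $\Delta_{[u,v]}$ on which $f$ is minimal is $\Delta_{[\mu_A,\mu_{A'}]}$, and $f$ vanishes on all labels of $[\mu_A,\mu_{A'}]$.
\end{pro}

\begin{proof}
By Theorem~\ref{main}(2), the interval $[\mu_A,\mu_{A'}]$ has a maximal chain with labels in $\ker f$. Any two maximal chains of a Bruhat interval are connected by changes of one element at a time \cite{BW}. By Proposition~\ref{planes}(3), all labels of $[\mu_A,\mu_{A'}]$ therefore lie in $\ker f$.

By \eqref{step}, the function $z\mapsto f(z(p))$ weakly increases along each generating relation of $\leq_A$ and of $\leq_{A'}$. So it is minimal at $\mu_A$, and hence on all of $[\mu_A,\mu_{A'}]$. A generating relation along which it is constant has its root in $\ker f$. Such a relation goes up in Bruhat order for $\leq_A$, and down for $\leq_{A'}$. If $z$ is a minimizer, then the relations $\mu_A\leq_Az$ and $\mu_{A'}\leq_{A'}z$ consequently give $\mu_A\leq z\leq\mu_{A'}$.
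\end{proof}

In particular, every edge of $\Delta_{[u,v]}$ is a covering relation. This property characterizes intervals.

\begin{thm}\label{converse}
A finite nonempty set $\cM\subseteq W$ is a Bruhat interval if and only if every edge of $\Delta_\cM$ joins two points $x(p)$ and $y(p)$ with $x\lhd y$.
\end{thm}

\begin{proof}
Assume the condition on the edges. Fix a linear form $h$ that is positive on $\Phi^+$ and injective on the vertices of $\Delta_\cM$. Let $u(p)$ and $v(p)$ be the vertices where $h$ is smallest and largest. Let $f$ be a linear form for which the ratios $f(\beta)/h(\beta)$, for $\beta\in\Phi^+$, are distinct and nonzero. Such forms are dense, since we exclude countably many hyperplanes. Ordering the roots by this ratio gives a reflection ordering, with initial section $A=\{\beta\in\Phi^+:f(\beta)<0\}$.

For $\tau\in\mathbb R$, consider the face of $\Delta_\cM$ on which $f-\tau h$ is minimal. Each of its edges is parallel to a root of ratio $\tau$, so this face is a vertex or an edge. As $\tau$ runs from $-\infty$ to $+\infty$, these faces trace a path from $u(p)$ to $v(p)$ along which $h$ increases. By the hypothesis and \eqref{step}, the path is a maximal chain of $[u,v]$. Its labels have increasing ratios, so it is the increasing one.

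At $\tau=0$, the path is at the element where the labels leave $A$, which is $\mu_A$. By Proposition~\ref{faces}, the form $f$ has the same minimum on $\Delta_\cM$ and on $\Delta_{[u,v]}$. This holds for a dense set of forms, so the two polytopes are equal and $\cM=[u,v]$.
\end{proof}

Every edge of a polytope of dimension at least $2$ lies in a two-dimensional face. We obtain the following criterion; for symmetric groups, compare \cite{BEW,JLLO}.

\begin{cor}
If $\dim\Delta_\cM\geq2$, then $\Delta_\cM$ is a Bruhat interval polytope if and only if all its two-dimensional faces are.
\end{cor}

\section{Parabolic Bruhat intervals}

Let $J\subseteq S$ and let $\pi\colon W\to W/W_J$ be the projection. For cosets $C$ and $D$, we write $C\leq_AD$ if some element of $C$ is $\leq_A$ some element of $D$. For $A=N(w)$, this is the partial order $\leq^w$ on $W/W_J$. Every Bruhat interval of $W/W_J$ has the form $\pi[u,v]$, with $u$ and $v$ minimal coset representatives, so we treat all such projections.

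Fix a point $q$ with $(q,\alpha_s)=0$ for $s\in J$ and $(q,\alpha_s)<0$ for $s\notin J$. Let $\Delta_{\pi[u,v]}$ be the convex hull of the points $z(q)$ with $z\in[u,v]$.

\begin{thm}
Let $u\leq v$ in $W$.
\begin{enumerate}
\item For every biclosed set $A$, there are $C,D\in\pi[u,v]$ such that $C\leq_AE\leq_AD$ for all $E\in\pi[u,v]$. In particular, $\pi[u,v]$ has a unique minimum and a unique maximum in each order $\leq^w$.
\item Every face of $\Delta_{\pi[u,v]}$ is $\Delta_{\pi[x,y]}$ for some $u\leq x\leq y\leq v$, and every edge is parallel to a root.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), project the two extrema given by Theorem~\ref{main}.

For (2), note that \eqref{step} holds for $q$ with $c\geq0$. Hence, for every linear form $g$, the element $\mu_B$ with $B=\{\beta\in\Phi^+:g(\beta)<0\}$ minimizes $g$ on both $\Delta_{[u,v]}$ and $\Delta_{\pi[u,v]}$.

Let $F$ be the face of $\Delta_{\pi[u,v]}$ on which $f$ is minimal, and let $[x,y]$ be the interval attached to $f$ by Proposition~\ref{faces}. Then $x(q)\in F$, and $f$ vanishes on the labels of $[x,y]$. So $\Delta_{\pi[x,y]}\subseteq F$.

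Conversely, each vertex of $F$ is the unique minimizer of a form $g=f+\varepsilon f'$, for a suitable $f'$ and all small $\varepsilon>0$. It therefore equals $\mu_B(q)$, with $B$ as above. For small $\varepsilon$, the minimizers of $g$ on $\Delta_{[u,v]}$ lie in $\Delta_{[x,y]}$, so $\mu_B\in[x,y]$. Thus $F=\Delta_{\pi[x,y]}$. If $F$ is an edge, then some cover in $[x,y]$ joins its two vertices, and $F$ is parallel to the label of that cover.
\end{proof}

\begin{rem}
The faces of a parabolic interval need not be parabolic intervals, contrary to the wording of \cite[Theorem~6.3]{CDM}. For $W=S_3$ and $|J|=1$, the quotient is a chain of three cosets and its polytope is a triangle. The edge joining the bottom to the top is the projection of a covering relation of $W$, but it is not an interval of $W/W_J$.
\end{rem}

\end{document}
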